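\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,multicol}
\title{Complete curves and invariants for some discriminant complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\dd}{\underline{d}}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathbf I}
\newcommand{\UU}{\mathbf U}
\newcommand{\GG}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator\Sym{Sym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We prove that over $\Fp$, for all sufficiently large $p$, every smooth intersection of a quadric and a cubic in $\PP^3$ belongs to a non-isotrivial complete family of smooth space curves. This answers, in large characteristic, two questions of O.~Benoist. Over $\C$ we prove that the ring of polynomial invariants of ``a quadric, and a cubic modulo the quadric'' is not finitely generated, so the parameter space of these complete intersections is not a Mori dream space. Finally, the discriminant spans an extremal ray of the effective cone for bidegree $(2,3)$ in $\PP^3$, but is big for bidegree $(d_1,d_2)$ in $\PP^n$ when $n\geq4$ and $d_2$ is large.
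\end{abstract}

\section{Introduction and main results}\label{intro}

Fix an algebraically closed field $K$, an integer $n\geq 3$ and a pair of integers $\dd=(d_1,d_2)$ with $2\leq d_1<d_2$. Write $S_d$ for the space of forms of degree $d$ in $z_0,\ldots,z_n$, and put $\Pi_{\dd,n}=S_{d_1}\oplus S_{d_2}$. The pairs $(f_1,f_2)$ that fail to define a smooth subscheme of codimension 2 in $\PP^n$ form an irreducible hypersurface $\Sigma_{\dd,n}\subset\Pi_{\dd,n}$. The additive group $\UU_{\dd,n}=S_{d_2-d_1}$ acts on $\Pi_{\dd,n}$ by
\begin{equation}\label{action}
g\cdot(f_1,f_2)=(f_1,f_2+gf_1).
\end{equation}
Together with the rescalings of $f_1$ and $f_2$ it generates a group $\GG_{\dd,n}$, and
$$\HH_{\dd,n}=(\Pi_{\dd,n}\setminus\Sigma_{\dd,n})/\GG_{\dd,n}$$
is the Hilbert scheme of smooth complete intersections of bidegree $\dd$.

A.~Gorinov \cite{gor} proved a division theorem for the action of $\GL_{n+1}(\C)$ on $\Pi_{\dd,n}\setminus\Sigma_{\dd,n}$, and asked what happens for $\GG_{\dd,n}$. When the degrees differ, there can be no such theorem: the first Betti number of the group is 2, and that of the discriminant complement is 1. The missing generator reappears as a nonzero class in $H^2(\HH_{\dd,n},\Q)$. The geometric question behind this is whether that class is detected by a complete curve. In other words, can a smooth complete intersection move in $\PP^n$ along a complete curve without ever becoming singular? For hypersurfaces, or for equal degrees, it cannot, because the Hilbert scheme is affine. For $d_1<d_2$ this is a question of O.~Benoist \cite[question 0.2]{ben1}. Our first result is the following.

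\begin{theorem}\label{complete}
There is a number $p_0$ with the following property. If $p>p_0$ is prime and $K=\Fp$, then every point of $\HH_{(2,3),3}$ lies on a complete curve in $\HH_{(2,3),3}$. The curve can be chosen so that the corresponding family of genus 4 curves is not isotrivial.
\end{theorem}

\begin{corollary}\label{cor}
Over every algebraically closed field of characteristic $p>p_0$ there is a non-isotrivial family of smooth curves in $\PP^3$ whose base is a complete curve.
\end{corollary}

Complete families of smooth space curves were studied by M.-C.~Chang and Z.~Ran \cite{cr1,cr2}, and the existence of a nontrivial one with non-planar members was asked about in \cite[p.~57]{hm}. Benoist \cite{ben2} found the first examples. They consist of curves of genus 2 and degree 5, and are isotrivial. He left open whether non-isotrivial families exist, and to our knowledge none was known in any characteristic. Complete families of {\it abstract} non-hyperelliptic curves of genus 4 are easily obtained from the Satake compactification. Their canonical models lie in a $\PP^3$-bundle over the base, and the problem is to make that bundle trivial. We do not settle this problem in characteristic 0 or in small characteristic.

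The variety $\HH_{\dd,n}$ has a natural compactification $\bar\HH_{\dd,n}$, the projective bundle over $\PP(S_{d_1})$ with fibre $\PP(S_{d_2}/f_1S_{d_2-d_1})$ over $[f_1]$. Its boundary is an irreducible divisor $\Delta$, and its Cox ring is the ring of invariants
$$\II_{\dd,n}=K[\Pi_{\dd,n}]^{\UU_{\dd,n}}.$$
Benoist proposed to find complete curves by contracting $\Delta$. This led him to ask whether $\bar\HH_{\dd,n}$ is a Mori dream space (equivalently, by \cite{hk}, whether $\II_{\dd,n}$ is finitely generated), and whether $\Delta$ spans an extremal ray of the effective cone \cite[questions 0.3 and 0.4]{ben1}. He answered both questions affirmatively in the degenerate cases $d_1=1$ and $n=1$. For $\dd=(2,3)$, $n=3$ he attributes them to S.~Casalaina-Martin, D.~Jensen and R.~Laza, who use this space in the Hassett--Keel programme for genus 4 \cite{cjl}. We show that in general both answers are negative.

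\begin{theorem}\label{nonfg}
Let $K=\C$. For every $n\geq3$ the ring $\II_{(2,3),n}$ is not finitely generated. Thus $\bar\HH_{(2,3),n}$ is not a Mori dream space.
\end{theorem}

For $n=3$ this says that the linear action (\ref{action}) of $\C^4$ on $\C^{30}$ is a counterexample to Hilbert's fourteenth problem, and that a certain $\PP^{15}$-bundle over $\PP^9$ has an infinitely generated Cox ring. The counterexamples of M.~Nagata \cite{nagata} and S.~Mukai \cite{mukai}, and the projective bundles over toric varieties in \cite{ghps}, are built from blow-ups of projective spaces. Ours comes from the curvature of the Hodge bundle.

\begin{theorem}\label{cone}
\begin{enumerate}
\item Let $K=\C$. Every regular function on $\HH_{(2,3),3}$ is constant, and $\Delta$ spans an extremal ray of the effective cone of $\bar\HH_{(2,3),3}$.
\item Let $n\geq4$, and let $d_2$ be sufficiently large in terms of $n$ and $d_1$. Then, for any $K$, the divisor $\Delta\subset\bar\HH_{\dd,n}$ is big. In particular it is not extremal, and all complete curves in $\HH_{\dd,n}$ lie in one proper closed subset.
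\end{enumerate}
\end{theorem}

As in \cite{ben2}, the last step in the proof of theorem \ref{complete} is the Lange--Stuhler theorem: a strongly semistable bundle on a curve over $\Fp$ becomes projectively trivial on a finite cover. Strong semistability is hard to verify on a given curve. We look instead for a curve in the {\it flag bundle} of the Hodge bundle on which the four tautological line bundles have the same degree. This condition is numerical, and it is the equation for a critical point of the volume polynomial of the flag bundle. In genus 4 the polynomial can be computed, and it has such a critical point in the interior of a cone of nef classes. M.~Artin's contraction theorem then allows us to keep the curve away from the boundary.

Theorem \ref{nonfg} uses a dictionary between invariants and vector-valued Teichm\"uller modular forms, of the kind developed for genus 3 in \cite{cfg}. Its model is the fact that vector-valued Siegel modular forms of degree 2 do not form a finitely generated ring (C.~Grundh, see \cite{vdg}). The vanishing theorem that we need is an analogue, for the moduli of curves, of the vanishing of Siegel modular forms of small weight \cite{weis}. The second part of theorem \ref{cone} adapts J.-P.~Demailly's probabilistic use of the holomorphic Morse inequalities \cite{dem2}.

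Section \ref{prelim} collects the background material. In section \ref{flag} we compute intersection numbers on the flag bundle, and in section \ref{sym} we prove one vanishing and one existence result for sections of symmetric powers. The theorems are deduced in section \ref{proofs}. Section \ref{discussion} lists some open questions and is followed by an index of notation.

\section{Notation and preliminaries}\label{prelim}

The ground field is $\C$ unless another one is named. For a vector space or bundle $F$, the symbol $\PP(F)$ stands for the variety of lines in $F$. Classes and forms are denoted by the same letters as their pullbacks. For $\mu\in\R^4$ we put $|\mu|=\mu_1+\cdots+\mu_4$, and we write $\one=(1,1,1,1)$.

\subsection{Some facts about vector bundles}

Let $F$ be a Hermitian holomorphic vector bundle. Let $R$ be the curvature of its Chern connection $\nabla$, normalised so that its trace represents $c_1(F)$. For $y\in F$ we write $R(y)=\langle Ry,y\rangle$; this is a real $(1,1)$-form, which we also view as a Hermitian form on the tangent space of the base. The connection splits the tangent spaces of $\PP(F)$ into vertical and horizontal parts. If $\|y\|=1$, the curvature form of $\OO_{\PP(F)}(1)$ at $[y]$ is
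\begin{equation}\label{curv}
(\mbox{the Fubini--Study form})\oplus(-R(y))
\end{equation}
with respect to this splitting.

We shall need two known results that are special to $\Fp$.

\begin{Prop}\label{charp}
Let $K=\Fp$.
\begin{enumerate}
\item A nef and big line bundle on a projective surface is semiample.
\item Suppose that a vector bundle on a smooth projective curve has a filtration whose quotients are line bundles of the same degree. Then its pullback to some smooth finite cover of the curve is a direct sum of isomorphic line bundles.
\end{enumerate}
\end{Prop}

The first assertion is due to Artin \cite{artin}; see \cite[corollary 0.3]{keel}. In the second, all Frobenius pullbacks of the bundle have a filtration of the same kind and are therefore semistable. So the theorem of Lange and Stuhler \cite[Satz 1.9]{ls} applies, in the form given in \cite[\S1.1]{ben2}.

\subsection{Line bundles on $\bar\HH_{\dd,n}$}

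The Picard group of $\bar\HH_{\dd,n}$ consists of the bundles $\OO(l_1,l_2)$, where $\OO(1,0)$ comes from $\PP(S_{d_1})$ and $\OO(0,1)$ is the relative hyperplane bundle. The sections of $\OO(l_1,l_2)$ are the elements of $\II_{\dd,n}$ of bidegree $(l_1,l_2)$, see \cite{ben1}. In every characteristic the class of $\Delta$ is a positive multiple of $(\delta_1,\delta_2)$, where
\begin{equation}\label{bideg}
\begin{split}
\delta_1&=d_2\sum_{i+j=n-1}(j+1)(d_2-1)^i(d_1-1)^j,\\
\delta_2&=d_1\sum_{i+j=n-1}(i+1)(d_2-1)^i(d_1-1)^j,
\end{split}
\end{equation}
see \cite{ben0}. For $\dd=(2,3)$, $n=3$ this gives $(33,34)$.

\subsection{The Hodge bundle in genus 4}\label{hodge}

Let $M^\circ$ be the moduli space of smooth non-hyperelliptic curves of genus 4 with a symplectic level 3 structure. It is a smooth irreducible variety of dimension 9 that carries a universal curve. Its cotangent space at $C$ is $H^0(C,\omega_C^2)$. Let $E$ be the Hodge bundle, with fibres $E_C=H^0(C,\omega_C)$, and give it the $L^2$ metric. By Griffiths' formula \cite{grif}, up to a positive constant
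\begin{equation}\label{griffiths}
R(\eta)(\theta)=\|\theta\cdot\eta\|^2\qquad(\eta\in E_C,\ \theta\in T_CM^\circ).
\end{equation}
Here $\theta\cdot\eta\in E_C^*$ is the functional $\eta'\mapsto\theta(\eta\eta')$.

\begin{Prop}\label{compact}
There is a smooth projective variety $M\supset M^\circ$ whose boundary is a simple normal crossings divisor $\bigcup D_i$, and an extension of $E$ to a vector bundle on $M$, with the following properties. Put $\lambda=c_1(E)$.
\begin{enumerate}
\item $E$ is nef, and $c(E)c(E^*)=1$ in $H^*(M,\Q)$.
\item $\lambda^9>0$, and $\lambda^8\cdot D_i=0$ for all $i$.
\item There is a $\Q$-divisor $D=\sum e_iD_i$, with all $e_i>0$, such that $\lambda-tD$ is ample for $0<t\leq1$.
\item The curvature forms of $\OO_{\PP(E^*)}(1)$ and $\det E$ over $M^\circ$ extend over $M$ to closed positive currents that represent the first Chern classes of these bundles.
\end{enumerate}
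\end{Prop}

{\bf Proof.} Let $J$ be the locus of non-hyperelliptic Jacobians in the Satake compactification of $\mathcal A_4$, and let $\bar J$ be its closure. The closed set $\bar J\setminus J$ consists of hyperelliptic Jacobians, products and boundary points, so it has dimension 7. The Torelli map $M^\circ\to J$ is finite. Hence the normalisation $M^*$ of $\bar J$ in the function field of $M^\circ$ is a normal projective variety, and it contains $M^\circ$ with a complement of codimension 2.

Blow up this complement, and then resolve singularities by blow-ups with centres outside $M^\circ$. We obtain $\varphi:M\to M^*$ and a divisor $D=\sum e_iD_i$, $e_i>0$, such that $-D$ is $\varphi$-ample. Because of the level structure, the universal curve has stable reduction at the generic point of each $D_i$. By \cite{djo} it extends to a stable curve over $M$. We let $E$ be the Hodge bundle of this curve.

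Then $E$ is nef by the semipositivity theorem \cite[theorem 5]{kaw}, and $c(E)c(E^*)=1$ is Mumford's relation \cite[\S5]{mum}. The class $\lambda$ is the pullback of an ample class on the Satake compactification \cite[chapter V]{fc}, and hence of an ample class on $M^*$. This gives the second assertion, and also the third once $D$ is replaced by a small multiple.

Near a boundary point, the $L^2$ norm is bounded below by the integral over the complement of a neighbourhood of the nodes, and this integral is a continuous metric on $E$. So the dual norms on $E^*$ and $\det E^*$ are locally bounded above. Their logarithms are plurisubharmonic on the total spaces over $M^\circ$, by (\ref{griffiths}). They therefore extend plurisubharmonically over $M$, which is the last assertion.~$\clubsuit$

\subsection{Equations and frames}\label{frames}

Let $\mathcal M$ be the stack of smooth non-hyperelliptic curves of genus 4, so that $\mathcal M=[M^\circ/\mathrm{Sp}_8(\Z/3)]$. For $\nu\in\Z^4$ with $\nu_1\geq\cdots\geq\nu_4$, let $E_\nu$ be the bundle obtained from $E$ by the irreducible representation of $\GL_4$ with highest weight $\nu$. Put
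$$\Gamma=\{\nu\mid H^0(\mathcal M,E_\nu)\neq0\}.$$

\begin{Prop}\label{dictionary}
\begin{enumerate}
\item If $\II_{(2,3),3}$ is finitely generated, then $\Gamma$ is a finitely generated monoid.
\item If $\Gamma$ contains no $\nu\neq0$ with $|\nu|=0$, then all regular functions on $\HH_{(2,3),3}$ are constant.
\end{enumerate}
\end{Prop}

{\bf Proof.} We omit the subscripts $(2,3),3$. The points of $\HH$ are the canonical models of non-hyperelliptic curves of genus 4. Let $\mathcal F$ be the frame bundle of $E$ over $\mathcal M$. It is a principal $\C^*$-bundle over $\HH$. By the Peter--Weyl theorem, the multiplicity spaces of the $\GL_4$-module $\OO(\mathcal F)$ are the spaces $H^0(\mathcal M,E_\nu)$. The subring $\OO(\HH)$ is the sum of the components with $|\nu|=0$. The component with $\nu=0$ consists of constants, because $M^*\setminus M^\circ$ has codimension 2. This proves the second assertion.

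A pair $(f_1,f_2)\in\Pi\setminus\Sigma$ defines a curve $C$ together with a basis of $H^0(C,\omega_C)$, namely the residues of the forms
$$\frac{z_j}{f_1f_2}\sum_{i=0}^3(-1)^iz_i\,dz_0\wedge\cdots\wedge\widehat{dz_i}\wedge\cdots\wedge dz_3,\qquad j=0,\ldots,3.$$
The basis is unchanged by $\UU$. It is multiplied by $(s_1s_2)^{-1}$ when $(f_1,f_2)$ is replaced by $(s_1f_1,s_2f_2)$. So $\mathcal F$ is the quotient of the principal $(\C^*)^2$-bundle $(\Pi\setminus\Sigma)/\UU\to\HH$ by the subgroup $\{s_1s_2=1\}\cong\C^*$. If $h\in\II$ is an equation of $\Sigma$, then
$$\OO(\mathcal F)=\II[1/h]^{\C^*}.$$
Thus the domain $\OO(\mathcal F)$ is finitely generated if $\II$ is. In that case its ring of invariants under a maximal unipotent subgroup of $\GL_4$ is finitely generated too \cite[theorem 9.4]{gross}. Hence so is the monoid of weights of that ring, which is isomorphic to $\Gamma$.~$\clubsuit$

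\section{The flag bundle of the Hodge bundle}\label{flag}

Let $\pi:X\to M$ be the bundle of complete flags in $E$; it has dimension 15. Put $X^\circ=\pi^{-1}(M^\circ)$ and $X_i=\pi^{-1}(D_i)$. Let $\pi^*E=E^0\supset E^1\supset\cdots\supset E^4=0$ be the tautological filtration. Set
$$x_j=c_1(E^{j-1}/E^j),\qquad L_\mu=\sum_{j=1}^4\mu_jx_j,\qquad
\Omega=\{\mu\in\R^4\mid\mu_1>\mu_2>\mu_3>\mu_4>0\}.$$
Thus $L_{\one}=\lambda$. For integers $\nu_1\geq\cdots\geq\nu_4$, the direct image of the line bundle $L_\nu$ is $E_\nu$.

\begin{lemma}\label{ample}
If $\mu\in\Omega$, then $L_\mu$ is nef and big, and $L_\mu-tD$ is ample for $0<t\leq\mu_4$.
\end{lemma}

{\bf Proof.} The classes $x_1+\cdots+x_j=c_1(E^0/E^j)$ are nef, since $E^0/E^j$ is a quotient of a nef bundle. So $L_\mu$ and $L_{\mu-\mu_4\one}$ are nef. The latter is also $\pi$-ample. Its sum with the pullback of the ample class $\mu_4\lambda-tD$ is therefore ample, and this sum is $L_\mu-tD$. Since $D$ is effective, $L_\mu$ is big.~$\clubsuit$

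\subsection{The calculation of the volume}

Put $v(\mu)=L_\mu^{15}$, $\partial=\sum_j\partial/\partial\mu_j$ and
$$P(\mu)=\prod_{i=1}^4\mu_i\prod_{i<j}(\mu_i^2-\mu_j^2).$$

\begin{lemma}\label{numbers}
\begin{enumerate}
\item If $w$ is a homogeneous polynomial of degree 14 in $x_1,\ldots,x_4$, then $w\cdot X_i=0$ for all $i$.
\item We have $v=c\,\partial P$ for a constant $c>0$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Let $\Lambda$ be the Grassmannian of Lagrangian subspaces of $\C^8$. Its rational cohomology is generated by the Chern classes of the tautological quotient bundle $Q$, subject only to $c(Q)c(Q^*)=1$. By proposition \ref{compact} there is a homomorphism $H^*(\Lambda,\Q)\to H^*(M,\Q)$ that sends $c_j(Q)$ to $c_j(E)$. Counting complex degrees, the Poincar\'e polynomial of $\Lambda$ is $\prod_{j=1}^4(1+t^j)$. So the parts of degrees 8, 9 and 10 are one-dimensional, and they are spanned by powers of the ample class $c_1(Q)$.

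Consequently,
\begin{equation}\label{eight}
\mbox{every polynomial of degree 8 in the $c_j(E)$ is a multiple of $\lambda^8$.}
\end{equation}
Applying this to $\pi_*w$ and using $\lambda^8\cdot D_i=0$, we get the first assertion.

The flag bundle of $Q$ is the flag variety $X'$ of $\mathrm{Sp}_8$. Let $L'_\mu$ be the class on $X'$ defined in the same way as $L_\mu$. The direct images of $L_\mu^{15}$ and $(L'_\mu)^{15}$ are given by one universal polynomial in the Chern classes. So they equal $u(\mu)\lambda^9$ and $u(\mu)c_1(Q)^9$ with the same coefficient $u(\mu)$. Hence $v(\mu)$ is a fixed positive multiple of
$$c_1(Q)(L'_\mu)^{15}=\tfrac1{16}\,\partial\big((L'_\mu)^{16}\big).$$
By the Borel--Hirzebruch formula \cite{bh}, $(L'_\mu)^{16}$ is a positive constant times the product of the values of $\mu$ on the positive coroots. This product is $P(\mu)$.~$\clubsuit$

\begin{lemma}\label{critical}
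There is $\mu^*\in\Omega$ such that the four numbers $x_jL_{\mu^*}^{14}$ are equal and positive, and the matrix $(x_ix_jL_{\mu^*}^{13})$ is invertible.
\end{lemma}

{\bf Proof.} Let $\mu^*$ be a point where $v$ attains its maximum on the simplex
$$\mu_1\geq\mu_2\geq\mu_3\geq\mu_4\geq0,\qquad|\mu|=1.$$
The maximum is positive by lemma \ref{ample}. Put $V=\prod_{i<j}(\mu_i-\mu_j)$, and consider the ten linear forms $\ell_{ij}=(\mu_i+\mu_j)/2$, $i\leq j$. We have $\partial V=0$ and $\partial\ell_{ij}=1$. So, up to a positive factor,
\begin{equation}\label{vol}
v=V\cdot\mathrm e_9(\ell_{ij}),
\end{equation}
where $\mathrm e_9$ is the ninth elementary symmetric function. In particular the coordinates of $\mu^*$ are distinct.

Suppose that $\mu^*_4=0$. Write $P=\mu_4P_1$, so that $v=c(P_1+\mu_4\partial P_1)$. The polynomial $P_1$ is even in $\mu_4$. Therefore at $\mu^*$
$$\frac1v\frac{\partial v}{\partial\mu_4}=\frac{\partial P_1}{P_1}
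=\sum_{i=1}^3\frac1{\mu_i}+\sum_{i<j}\frac2{\mu_i+\mu_j}\geq\sum_{i=1}^3\frac3{\mu_i}\geq27.$$
Since $v$ is homogeneous of degree 15, its derivative in the direction $(0,0,0,1)-\mu^*$ is at least $(27-15)v>0$. This direction points into the simplex, which contradicts the choice of $\mu^*$. Hence $\mu^*\in\Omega$. The partial derivatives $15x_jL_\mu^{14}$ of $v$ are then equal at $\mu^*$, and their common value is $15v(\mu^*)>0$.

It remains to show that the Hessian of $v$ is nondegenerate on $\Omega$. The function $\log\mathrm e_9$ is concave on the positive orthant \cite{ml}. The Hessian of $\log V$ is negative semidefinite, with kernel $\R\one$. Finally, $t\mapsto v(\mu+t\one)$ is proportional to the derivative of $\prod(\ell_{ij}+t)$. It is a polynomial of degree 9 with only real roots, so its logarithm has negative second derivative at $t=0$. By (\ref{vol}), the Hessian of $\log v$ is negative definite. So the Hessian of $v$ is negative definite on $\ker dv$. By Euler's formula it is positive on the vector $\mu$, and this vector is orthogonal to $\ker dv$ with respect to it. Hence it is nondegenerate.~$\clubsuit$

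\subsection{Fixing the curve class}

The curve class $L_{\mu^*}^{14}$ has the intersection numbers that we want. However, $\mu^*$ need not be rational, and $L_{\mu^*}$ is only nef. We now replace this class by one that is expressed through ample $\Q$-divisors, and can therefore be reduced modulo $p$.

\begin{Prop}\label{class}
There are ample $\Q$-divisors $A$ and $A'$ on $X$, and an effective $\Q$-divisor $Z$ supported on $\bigcup X_i$, such that
$$A^{13}(A'+Z)\,X_i=0\ \mbox{ for all $i$},\qquad A^{13}(A'+Z)\,x_j=1\ \mbox{ for $j=1,\ldots,4$}.$$
\end{Prop}

{\bf Proof.} Take a rational point $\mu\in\Omega$ close to $\mu^*$, and let $G$ be the matrix $(x_ix_jL_\mu^{13})$. By lemma \ref{critical}, $G$ is invertible and $G^{-1}\one$ is close to a positive multiple of $\mu^*$. So $G^{-1}\one\in\Omega$. Choose linearly independent rational vectors $\nu^1,\ldots,\nu^4\in\Omega$ such that $G^{-1}\one$ is a linear combination of them with positive coefficients. Choose also $b>1$ such that $b\mu-\nu^k\in\Omega$ for all $k$.

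In what follows $t>0$ is a small rational number. Put
$$A_t=L_\mu-tD,\qquad A_t^{(k)}=L_{\nu^k}-tD,\qquad\langle\alpha,\beta\rangle_t=A_t^{13}\alpha\beta.$$
By lemma \ref{ample} the classes $A_t$, $A_t^{(k)}$ and $bA_t-A_t^{(k)}$ are ample.

The polynomial $\phi_i(t)=A_t^{14}X_i$ is positive for small $t>0$, and $\phi_i(0)=0$ by lemma \ref{numbers}. So $t\phi_i'/\phi_i$ tends to a positive integer as $t\to0$. Hence, for small $t$,
$$0<\phi_i(t)\leq2t\phi_i'(t)=-28t\langle D,X_i\rangle_t.$$
Since $bA_t-A_t^{(k)}$ is ample, it follows that
\begin{equation}\label{bound}
0<\langle A_t^{(k)},X_i\rangle_t\leq b\phi_i(t)\leq-28bt\langle D,X_i\rangle_t.
\end{equation}

Consider the symmetric matrix $N=(\langle X_i,X_j\rangle_t)$. Its off-diagonal entries are nonnegative. By (\ref{bound}), it sends the positive vector $e=(e_i)$ of coefficients of $D$ to a vector with negative entries. Therefore
\begin{equation}\label{maxp}
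Nz\leq0\quad\mbox{implies}\quad z\geq0,
\end{equation}
the inequalities being coordinatewise. Indeed, otherwise there is $s>0$ such that $z+se\geq0$ and $z_i+se_i=0$ for some $i$. The $i$-th coordinate of $N(z+se)$ is then both nonnegative and negative. By (\ref{maxp}), $N$ is invertible.

Let $Z_t^{(k)}$ be the unique rational combination of the $X_i$ such that
$$\langle A_t^{(k)}+Z_t^{(k)},X_i\rangle_t=0\quad\mbox{for all $i$}.$$
From (\ref{bound}) and (\ref{maxp}) we get $0\leq Z_t^{(k)}\leq28btD$. Hence, as $t\to0$, the vector
$$w_t^k=\big(\langle A_t^{(k)}+Z_t^{(k)},x_j\rangle_t\big)_{j=1,\ldots,4}\in\Q^4$$
tends to $G\nu^k$. So for some small $t$ we have $\one=\sum c_kw_t^k$ with positive rational $c_k$. Take $A=A_t$, $A'=\sum c_kA_t^{(k)}$ and $Z=\sum c_kZ_t^{(k)}$.~$\clubsuit$

\section{Sections of symmetric powers}\label{sym}

\subsection{The Hodge bundle}

\begin{lemma}\label{vanishing}
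For $a\geq1$ the bundle $\Sym^aE$ has no nonzero regular sections over $M^\circ$.
\end{lemma}

{\bf Proof.} The variety $\PP(E^*)$ over $M$ has dimension 12. Put $\xi=c_1(\OO_{\PP(E^*)}(1))$; this class is nef. A nonzero section of $\Sym^aE$ over $M^\circ$ defines a divisor in $\PP(E^*)|_{M^\circ}$. The class of its closure is $a\xi$ plus a combination of the $D_i$.

Mumford's relation gives $\xi^8=0$. Also $\xi^7\lambda^4D_i=0$, by (\ref{eight}) and proposition \ref{compact}. So $\xi^7\lambda^4$ has degree zero on the closure of our divisor. As $\xi$ and $\lambda$ are nef, it has degree zero on every component. Since $a\geq1$, there is a component $Y$ that dominates $M$, and
\begin{equation}\label{zero}
\xi^7\lambda^4\cdot Y=0.
\end{equation}
We shall show that $Y$ is parallel for the Chern connection, and then that this is impossible.

\smallskip
{\it Step 1: $Y$ is tangent to the kernel of the curvature.} Let $\Theta$ and $\omega$ be the curvature forms of $\OO_{\PP(E^*)}(1)$ and $\det E$ over $M^\circ$. By (\ref{griffiths}) the form $\omega$ is positive definite on $M^\circ$, because $\Sym^2E_C\to H^0(C,\omega_C^2)$ is surjective for non-hyperelliptic $C$.

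For $y\in E_C^*$ let $\eta_y\in E_C$ be the vector such that $y=\langle\,\cdot\,,\eta_y\rangle$. It depends antilinearly on $y$. By (\ref{curv}) and (\ref{griffiths}) the form $\Theta$ is semipositive. Its kernel $\mathcal K$ at $[y]$ is the horizontal lift of the annihilator of the subspace $\eta_yE_C\subset H^0(C,\omega_C^2)$. So $\dim\mathcal K=5$, and $\Theta$ has rank 7. (Up to the identification $y\mapsto\eta_y$, this is the isoperiodic foliation.)

We claim that the integral of $\Theta^7\wedge\omega^4$ over the part of $Y$ above $M^\circ$ is at most $\xi^7\lambda^4\cdot Y$. Pull back the two currents of proposition \ref{compact} to a resolution of $Y$, and add $\varepsilon$ times a K\"ahler form to each. Their classes become K\"ahler. Write them by means of potentials with respect to K\"ahler forms in these classes, and truncate the potentials from below. We obtain positive currents with bounded potentials in the same classes, which agree with the previous ones on any prescribed compact set above $M^\circ$. Their Bedford--Taylor product \cite{bt} is a positive measure whose mass is the intersection number of the classes. Enlarging the compact set and letting $\varepsilon\to0$, we get the claim.

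By (\ref{zero}), the semipositive form $\Theta^7\wedge\omega^4$ vanishes on the tangent space $T$ of $Y$ at every smooth point above $M^\circ$. If $T$ did not contain $\mathcal K$, then $\Theta|_T$ would have rank 7, and $\omega$ would be positive definite on its 4-dimensional kernel $T\cap\mathcal K$. The form $\Theta^7\wedge\omega^4$ would then be nonzero on $T$. Hence $\mathcal K\subset T$.

\smallskip
{\it Step 2: $Y$ is parallel.} Over a suitable small open subset of $M^\circ$, the divisor $Y$ is given by a holomorphic section $f$ of $\Sym^mE$, $m\geq1$, whose value $f_C$ at each point is a reduced polynomial on $E_C^*$. Fix $C$ in this subset and put
$$q(y)=(\nabla f)_C(y)\in T_C^*M^\circ=H^0(C,\omega_C^2).$$
This is a polynomial in $y\in E_C^*$. Let $S\subset E_C^*$ be an irreducible component of $\{f_C=0\}$. Step 1 says that $q(y)\in\eta_yE_C$ for general $y\in S$. If $\eta_1,\ldots,\eta_4$ is a basis of $E_C$, this means that the polynomial map
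$$(y,\eta)\mapsto q(y)\wedge\eta\eta_1\wedge\eta\eta_2\wedge\eta\eta_3\wedge\eta\eta_4$$
vanishes on the set $\{(y,\eta_y)\mid y\in S\}$.

The set $S'=\{\eta_y\mid y\in S\}$ is an irreducible complex hypersurface in $E_C$. At a smooth point, the graph of the antiholomorphic bijection $y\mapsto\eta_y$ is a totally real submanifold of maximal dimension in $S\times S'$. So the graph is Zariski dense in $S\times S'$. Hence $q(y)\in\eta E_C$ for all $y\in S$ and all nonzero $\eta\in S'$. A nonzero quadratic differential is divisible by only finitely many holomorphic differentials up to scalars, whereas $\dim S'=3$. So $q$ vanishes on $S$.

This holds for every component $S$, and $f_C$ is reduced. Thus $f_C$ divides $q$, and $\nabla f=\alpha\otimes f$ for a 1-form $\alpha$.

\smallskip
{\it Step 3: the contradiction.} By step 2 the line $\C f_C\subset\Sym^mE_C$ is preserved by all curvature endomorphisms $R(\theta,\bar\theta)$ of $E_C$. Take for $\theta$ the evaluation of quadratic differentials at a point $z\in C$, in some local coordinate. By (\ref{griffiths}), the Hermitian form of $R(\theta,\bar\theta)$ is then a positive multiple of $\eta\mapsto|\eta(z)|^2$.

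These forms span the space of all Hermitian forms on $E_C$. Otherwise there would be a nontrivial identity $\sum h_{ij}\eta_i(z)\overline{\eta_j(z)}=0$, and treating $z$ and $\bar z$ as independent variables we would contradict the linear independence of the $\eta_i$. So the line $\C f_C$ is invariant under $\mathfrak{gl}(E_C)$. This is impossible, because $\Sym^mE_C$ is irreducible and has dimension $>1$.~$\clubsuit$

\subsection{Bundles of large rank}\label{steiner}

Let $W$ be a vector space of dimension $m+1\geq2$, and let $\tau:\C^r\times W\to\C^s$ be a bilinear map. Write $I_\tau(l_1,l_2)$ for the space of polynomials of bidegree $(l_1,l_2)$ on $W\times\C^s$ that are invariant under all the maps $(w,y)\mapsto(w,y+\tau(u,w))$, $u\in\C^r$.

Call $\tau$ {\it nondegenerate} if $\tau(u,w)\neq0$ whenever $u\neq0$ and $w\neq0$. In this case the cokernel $F_\tau$ of $\OO(-1)^r\to\OO^s$ is a vector bundle on $\PP(W)$ of slope $r/(s-r)$, and for $l_2\geq0$
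$$I_\tau(l_1,l_2)=H^0(\PP(F_\tau),\OO(l_1,l_2)).$$

\begin{lemma}\label{existence}
Given $m$ and a rational $\varepsilon>0$, there is $\sigma_0$ with the following property. Suppose that $s>r$, that $\sigma=r/(s-r)\geq\sigma_0$ and that $s-r\geq\sigma^{5/2}$. Then there are positive integers $l_1,l_2$ with $l_1/l_2\leq\sigma+\varepsilon$ such that $I_\tau(l_1,l_2)\neq0$ for every $\tau$.
\end{lemma}

{\bf Proof.} Fix an integer $e\geq\max(m,4/\varepsilon)$. The positive constants $c_1,c_2,\ldots$ below depend only on $m$, $e$ and $\varepsilon$, and $\sigma$ is assumed to be large. Put
$$j=\lceil e\sigma\rceil+1,\qquad N=\lceil r/j\rceil,\qquad r'=Nj,\qquad s'=N(j+e),\qquad t=\frac je+\frac\varepsilon2.$$
Then $t\leq\sigma+\varepsilon$, $r'\geq r$ and $N/j^2\geq c_1\sigma^{1/2}$. Moreover
$$s'\leq r+\frac{re}{e\sigma+1}+j+e=s-\frac{s-r}{e\sigma+1}+j+e\leq s.$$
Compose $\tau$ with a surjection $\C^s\to\C^{s'}$ and extend it by zero to $\C^{r'}\times W$. The invariants of the new map pull back injectively to invariants of $\tau$. So we may replace $(r,s)$ by $(r',s')$.

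The function $\tau\mapsto\dim I_\tau(l_1,l_2)$ is upper semicontinuous on the space of all bilinear maps. The function
$$\tau\mapsto(h^0-h^1)(\PP(F_\tau),\OO(l_1,l_2))$$
is lower semicontinuous on the open set of nondegenerate ones. Indeed, the cohomology is locally computed by a complex of vector bundles $\mathcal C^0\to\mathcal C^1\to\mathcal C^2\to\cdots$, and $h^0-h^1$ differs by a constant from the rank of $\mathcal C^1\to\mathcal C^2$. Comparing the two functions at a general point, we see that it suffices to find one nondegenerate $\tau$ with $h^0-h^1>0$ for some $(l_1,l_2)$ such that $l_1/l_2=t$.

Since $e\geq m$, there is a vector bundle $F_0$ of rank $e$ on $\PP(W)$ with a resolution
$$0\to\OO(-1)^j\to\OO^{j+e}\to F_0\to0.$$
(Identify $W$ with the polynomials of degree $\leq m$ in one variable, and multiply them by polynomials of degree $<j$.) We take $\tau$ with $F_\tau=F=F_0^{\oplus N}$.

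Give $F_0$ the quotient metric. Its curvature $R_0$ satisfies $R_0(u)\geq0$ for all $u\in F_0$. The form $\omega=\frac1j\operatorname{tr}R_0$ is semipositive and is the curvature of a metric on $\OO(1)$, so $\int\omega^m=1$. For a unit vector $u$ we have $R_0(u)\leq j\omega$. Hence the curvature $R$ of the direct sum $F$ satisfies
$$0\leq R(y)\leq j\omega\qquad(\|y\|=1),$$
and the mean of $R(y)$ over the unit sphere of a fibre is $\frac je\omega$.

By (\ref{curv}), the curvature $\Theta$ of the $\Q$-line bundle $\OO(t,1)$ at $[y]$ is the direct sum of the Fubini--Study form and $\Theta_y=t\omega-R(y)$. Demailly's strong Morse inequality \cite{dem1} says that, for $k$ sufficiently divisible and $\varkappa=\dim\PP(F)$,
$$(h^0-h^1)(\OO(kt,k))\geq\frac{k^\varkappa}{\varkappa!}\int_{\{\mathrm{ind}\,\Theta\leq1\}}\Theta^\varkappa-o(k^\varkappa).$$
Here the domain of integration is the set where $\Theta$ is nondegenerate with at most one negative eigenvalue. Up to a positive factor, the integral equals
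\begin{equation}\label{morse}
\int_{\PP(W)}\mathop{\mathrm{mean}}_{\|y\|=1}\big(1_{\{\mathrm{ind}\,\Theta_y\leq1\}}\Theta_y^m\big).
\end{equation}

At a point where $\omega$ is degenerate, all the $\Theta_y$ are degenerate, and both the integrand and $\omega^m$ vanish. Consider a point where $\omega>0$. For a tangent vector $\theta$ of $\omega$-length 1, the function $y\mapsto R(y)(\theta)$ on the unit sphere of $\C^{Ne}$ is $2j$-Lipschitz and has mean $j/e$. L\'evy's concentration inequality \cite{ledoux} says that an $L$-Lipschitz function on the unit sphere of $\R^k$ deviates from its mean by more than $\beta$ with probability at most $b_1\exp(-b_2k\beta^2/L^2)$, where $b_1,b_2$ are absolute constants. Apply it to the vectors $\theta_a$, $(\theta_a+\theta_b)/\sqrt2$ and $(\theta_a+i\theta_b)/\sqrt2$, where $(\theta_a)$ is an $\omega$-orthonormal basis. We find that $\Theta_y\geq\frac\varepsilon4\omega$ outside a set of probability at most
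$$\gamma=c_2\exp(-c_3N/j^2)\leq c_2\exp(-c_4\sigma^{1/2}).$$
For all $y$ we have $|\Theta_y^m|\leq(c_5\sigma)^m\omega^m$. Hence (\ref{morse}) is at least
$$(1-\gamma)(\varepsilon/4)^m-\gamma(c_5\sigma)^m,$$
which is positive for large $\sigma$.~$\clubsuit$

\section{Proofs of the theorems}\label{proofs}

\subsection{Proof of theorem \ref{complete}}

Take $A$, $A'$ and $Z$ as in proposition \ref{class}. These divisors, the varieties $X$ and $X_i$, the family of curves over $X^\circ$ and the filtration of its Hodge bundle are all defined over a finitely generated subring of $\C$ containing $\Z[1/3,e^{2\pi i/3}]$. After inverting an element of this ring, we may assume the following for every geometric fibre:
\begin{itemize}
\item $X$ and the $X_i$ are smooth, projective and irreducible;
\item $A$ and $A'$ are ample, and the equalities of proposition \ref{class} hold;
\item $X^\circ=X\setminus\bigcup X_i$ is the flag bundle of the Hodge bundle over the moduli space of non-hyperelliptic curves of genus 4 with level 3 structure.
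\end{itemize}
The resulting ring admits a homomorphism to $\Fp$ for all $p$ larger than some $p_0$. Fix such a homomorphism. From now on we work over $\Fp$ and keep the same notation.

Let $C\subset\PP^3$ be a point of $\HH_{(2,3),3}$, and choose a point $y\in X^\circ$ above it. Let $T$ be the intersection of 13 general divisors through $y$ in the linear system of a large multiple of $A$. The divisors through $y$ embed $X\setminus\{y\}$. So by Bertini's theorem \cite[th\'eor\`eme 6.3]{jou}, $T$ is an irreducible surface and each $T_i=T\cap X_i$ is an irreducible curve.

Consider the $\Q$-divisor $L=(A'+Z)|_T$. It is big, being the sum of an ample and an effective divisor. We have $L\cdot T_i=0$ by proposition \ref{class}. Any other irreducible curve $B_1\subset T$ is not contained in the support of $Z$, so $L\cdot B_1\geq A'\cdot B_1>0$. Thus $L$ is nef. By proposition \ref{charp}, a multiple of $L$ is the pullback of an ample divisor under a surjective morphism $\psi:T\to T'$ with connected fibres.

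The curves contracted by $\psi$ are exactly the $T_i$. So the set $\psi(\bigcup T_i)$ is finite and does not contain $\psi(y)$, and $\psi$ is bijective over its complement. A general hypersurface section of $T'$ of large degree through $\psi(y)$ is irreducible and misses this finite set. Its preimage is an irreducible complete curve $B_0\subset X^\circ$ through $y$, whose class on $T$ is a positive multiple of $L$. By proposition \ref{class},
$$x_1\cdot B_0=x_2\cdot B_0=x_3\cdot B_0=x_4\cdot B_0>0.$$

So the normalisation of $B_0$ carries a family of smooth non-hyperelliptic curves of genus 4 whose Hodge bundle is filtered by line bundles of the same positive degree. By proposition \ref{charp}, on a smooth finite cover $B$ the Hodge bundle becomes a direct sum of four isomorphic line bundles. The relative canonical map then embeds the family in $\PP^3\times B$, and defines a morphism $B\to\HH_{(2,3),3}$. A fibre above $y$ is projectively equivalent to $C$, so after a projective transformation the image of $B$ passes through $C$.

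The family is not isotrivial, because its Hodge bundle has positive degree. In particular the image of $B$ is a curve. This proves theorem \ref{complete}. Corollary \ref{cor} follows by extending the ground field.~$\clubsuit$

\subsection{Proof of theorem \ref{nonfg}}

Let $\C^*$ act by rescaling the variables $z_4,\ldots,z_n$. This action normalises $\UU_{(2,3),n}$. A polynomial on $\Pi_{(2,3),n}$ is $\C^*$-invariant exactly when it depends only on the restrictions of $f_1$ and $f_2$ to $\{z_4=\cdots=z_n=0\}$. So $\II_{(2,3),3}=(\II_{(2,3),n})^{\C^*}$, and it is enough to treat $n=3$.

Suppose that $\II_{(2,3),3}$ is finitely generated. By proposition \ref{dictionary}, the monoid $\Gamma$ is finitely generated. So the cone $\R_{\geq0}\Gamma$ is closed, and every rational point of it has a positive multiple in $\Gamma$.

If $\mu\in\Omega$ is rational, then $L_\mu$ is big by lemma \ref{ample}, so some multiple of it has a nonzero section over $X^\circ$. The product of the $\mathrm{Sp}_8(\Z/3)$-translates of this section is nonzero and invariant. Hence a positive multiple of $\mu$ lies in $\Gamma$.

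The cone $\R_{\geq0}\Gamma$ therefore contains the closure of $\Omega$, and in particular the point $(1,0,0,0)$. So $(a,0,0,0)\in\Gamma$ for some $a\geq1$. Since $E_{(a,0,0,0)}=\Sym^aE$, this contradicts lemma \ref{vanishing}.~$\clubsuit$

\subsection{Proof of theorem \ref{cone}}

Let $\nu\in\Gamma$ and $|\nu|=0$. The line bundle $L_\nu$ has a nonzero section over $X^\circ$, so it becomes effective on $X$ after a combination of the $X_i$ is added to it. By lemmas \ref{ample} and \ref{numbers}, we have $L_\nu L_\mu^{14}\geq0$ for all $\mu\in\Omega$. At $\mu=\mu^*$ this number is a multiple of $|\nu|$, and hence is zero. So $\mu^*$ is an interior minimum, and $L_\nu x_jL_{\mu^*}^{13}=0$ for all $j$. Lemma \ref{critical} now gives $\nu=0$.

By proposition \ref{dictionary}, the regular functions on $\HH_{(2,3),3}$ are constant. Thus $h^0(k\Delta)=1$ for all $k\geq0$, and the effective divisor $\Delta$ is not big. It therefore lies on the boundary of the two-dimensional effective cone. This proves the first part.

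For the second part, apply lemma \ref{existence} with $\varepsilon=1/4$, $W=S_{d_1}$, and $\tau$ the multiplication $S_{d_2-d_1}\times S_{d_1}\to S_{d_2}$. Here $r=\binom{d_2-d_1+n}n$ and $s=\binom{d_2+n}n$. As $d_2\to\infty$,
$$s-r\sim\frac{d_1d_2^{n-1}}{(n-1)!},\qquad
\sigma=\frac r{s-r}=\frac{d_2}{nd_1}-\frac{(n+1)(d_1-1)}{2nd_1}+o(1).$$
Since $n\geq4$, the hypotheses of the lemma hold for large $d_2$. We have $(n+1)(d_1-1)/(2nd_1)>1/4$, and (\ref{bideg}) gives $\delta_1/\delta_2\geq d_2/(nd_1)$. So for large $d_2$ some $\OO(l_1,l_2)$ with $l_2>0$ and
$$\frac{l_1}{l_2}\leq\sigma+\frac14<\frac{\delta_1}{\delta_2}$$
has a nonzero section over $\C$. The projective bundle $\bar\HH_{\dd,n}$ is defined over $\Z$, so by semicontinuity the same line bundle has a nonzero section over every $K$. Let $Y$ be its zero divisor.

The class $(t,1)$ is ample for large $t$, and $(\delta_1,\delta_2)$ is a combination of $(t,1)$ and $(l_1,l_2)$ with positive coefficients. So $\Delta$ is big. A complete curve in $\HH_{\dd,n}$ has intersection number zero with $\Delta$. It therefore has negative intersection number with $Y$, and is contained in $Y$.~$\clubsuit$

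\section{Discussion}\label{discussion}

\subsection{The ground field in theorem \ref{complete}}

The proof uses both characteristics. Proposition \ref{class} rests on the nefness of the Hodge bundle, which can fail in characteristic $p$. This is why finitely many primes are lost, and we have not estimated $p_0$. The field $\Fp$ is then used twice: to contract the curves $T_i$, and to trivialise a projective bundle by a finite cover. Both assertions of proposition \ref{charp} are false over $\C$.

By the first part of theorem \ref{cone}, regular functions give no obstruction to complete curves in $\HH_{(2,3),3}$ over $\C$. By theorem \ref{nonfg}, the Mori dream space criterion of \cite{ben1} cannot produce them.

\subsection{Some open questions}

\begin{itemize}
\item Does $\HH_{(2,3),3}$ contain a complete curve over $\C$? Equivalently, is there a non-isotrivial complete family of smooth non-hyperelliptic complex curves of genus 4 whose Hodge bundle is a sum of four isomorphic line bundles?
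\item Does theorem \ref{complete} hold for all primes?
\item Does the second part of theorem \ref{cone} hold for $n=3$? In this case $s-r$ has the same order of growth as $\sigma^2$, so lemma \ref{existence} does not apply.
\item Is $\II_{\dd,n}$ finitely generated for any $n\geq3$ and $2\leq d_1<d_2$?
\end{itemize}

\section*{Index of notation}

\begin{multicols}{2}
\noindent
$\Pi_{\dd,n},\Sigma_{\dd,n},\UU_{\dd,n},\GG_{\dd,n}$, \S\ref{intro}\\
$\HH_{\dd,n},\bar\HH_{\dd,n},\Delta,\II_{\dd,n}$, \S\ref{intro}\\
$|\mu|,\one,R(y),\delta_1,\delta_2$, \S\ref{prelim}\\
$M^\circ,M^*,M,D_i,D,E,\lambda$, \S\ref{hodge}\\
$E_\nu,\Gamma$, \S\ref{frames}\\
$X,X^\circ,X_i,x_j,L_\mu,\Omega$, \S\ref{flag}\\
$\mu^*$, lemma \ref{critical}\\
$I_\tau,F_\tau$, \S\ref{steiner}
\end{multicols}

\end{document}
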